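\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}\newcommand{\q}{/\!/}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ell}{Ell}\DeclareMathOperator{\Cusp}{Cusp}

\begin{document}
\title{Semiorthogonal decompositions and extended quotients}
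\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a finite group $G$ act effectively on a smooth quasi-projective complex
variety $X$, and suppose that the extended quotient $X\q G$ is smooth. We prove
that the equivariant derived category of $X$ has a semiorthogonal
decomposition, linear over $X/G$, whose pieces are the derived categories of
the connected components of $X\q G$. This settles the conjecture of Polishchuk
and Van den Bergh, in the corrected form proposed by Pan, in every dimension.

For the reflection groups which occur as stabilizers, we construct
decompositions that are invariant under normalizers and compatible with
parabolic subgroups, so that they glue. Their pieces are indexed by real
numbers. For a real reflection group, these numbers come from the central
characters of tempered modules over a graded Hecke algebra.
\end{abstract}

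\section{Introduction}

Let a finite group $G$ act effectively on a smooth quasi-projective complex
variety $X$. The extended quotient is
\[
X\q G=\bigsqcup X^g/C(g),
\]
where $g$ runs over representatives of the conjugacy classes and $C(g)$ is the
centralizer. When this variety is smooth, it has the same Hochschild homology
as the stack $[X/G]$. Polishchuk and Van den Bergh \cite[Conjecture A]{PV}
predicted that $D^b([X/G])$ then has a semiorthogonal decomposition with pieces
$D^b(X^g/C(g))$.

Read literally, this asks that the components of a disconnected $X^g/C(g)$
give completely orthogonal subcategories. Pan \cite{Pa} showed that this can
fail for curves. He restated the conjecture with one piece for each connected
component \cite[Conjecture 2]{Pa}. Our main result, Theorem \ref{main}, proves
it in this form. \emph{If $X\q G$ is smooth, then the derived categories of its
connected components, taken in any order, are the pieces of a semiorthogonal
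decomposition of $D^b([X/G])$.}

\medskip

Locally $[X/G]$ is the quotient of a vector space by a reflection group, but
decompositions of these local models do not glue in general. Monodromy along a
stratum may act by outer automorphisms of the stabilizer. One component of
$X\q G$ may have several branches over a point of $X/G$, and the corresponding
local pieces must then be completely orthogonal. Finally, a glued piece might
live on the wrong covering of a stratum, or be twisted by a Brauer class.

In \S3 we list conditions on the local models, and in \S4 we show that they
remove these obstructions. We construct such local models for real reflection
groups in \S5, and for the other groups in \S6. Three examples are given in \S7.

\medskip

For nonlinear actions the conjecture was known for curves \cite{PV,Pa}, for
wreath products acting on powers of a curve \cite{PV}, for certain invariant
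divisors \cite{LP}, for a class of actions on abelian varieties \cite{LR}, for
cyclic covers (see the list in \cite{LR}), and, by a theorem of Lim quoted in
\cite[\S3.3]{Pa}, when the stabilizers are elementary abelian $2$-groups.
Linear actions are treated in \cite{PV} for types $A$, $B$, $G_2$, $F_4$ and
$G(m,1,n)$, in \cite{B+,Kr} for groups of rank two, and in \cite{IN} for real
groups of rank three.

For Weyl groups, the decompositions in \cite{PV} come from the Springer
correspondence and build on work of Kato \cite{Ka}. We need decompositions
which also respect the diagram automorphisms of $B_2$, $G_2$ and $F_4$, and
which exist for non-crystallographic groups. We therefore work with a real
hyperplane arrangement in place of the nilpotent cone.

\section{Extended quotients}

An \emph{orbifold} is a smooth connected separated Deligne--Mumford stack $\cX$
over $\C$, with trivial generic stabilizer, whose coarse space $Y$ is a
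variety. Its extended quotient is the coarse space of its inertia stack; for
$[X/G]$ this is $X\q G$. \'Etale locally on $Y$, an orbifold is $[V/W]$, where
$W$ is the stabilizer of a point and $V$ is the tangent space there.

\begin{defn}
A finite group $W\subset\GL(V)$ is \emph{good} if $V\q W$ is smooth. An
orbifold is \emph{good} if its extended quotient is smooth, or equivalently if
all its stabilizers are good.
\end{defn}

A good group is a reflection group, and each $V^g/C(g)$ is an affine space on
which the scalars act with positive weights. Parabolic subgroups and
irreducible factors of good groups are good. We write $N(W)$ for the normalizer
of $W$ in $\GL(V)$, and $\Ell(W)$ for the $N(W)$-set of conjugacy classes of
elements $g$ with $V^g=0$. We use the Shephard--Todd classification \cite{LT}.

\begin{lem}\label{list}
An irreducible good group of rank $n$ is of one of four kinds:
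\begin{itemize}
\item[\rm(I)] a real group $A_n$, $B_n$, $I_2(m)$, $F_4$, $H_3$ or $H_4$;
\item[\rm(II)] $G(m,1,n)$ with $m\ge3$;
\item[\rm(III)] $G(4,2,2)$, $G(4,2,3)$ or $G_{24}$;
\item[\rm(IV)] any other good group. Such a group contains at least $n$ scalars.
\end{itemize}
\end{lem}

\begin{proof}
Let $g\in G(m,p,n)$ be the permutation matrix of a $k$-cycle, $2\le k<n$. Its
centralizer acts on $V^g=\C\oplus\C^{n-k}$ as the group of pairs
$(a,h)\in\mu_m\times G(m,1,n-k)$ such that $a^k$ times the product of the
nonzero entries of $h$ lies in $\mu_{m/p}$. If this is a reflection group, it
is the product of its intersections with the two factors, and so $p$ divides
$k$. Hence a good $G(m,p,n)$ with $n\ge3$ has $p=1$ or $(p,n)=(2,3)$. In
particular $D_4$ is not good. Neither are $E_6$, $E_7$, $E_8$ and $G_{33}$,
which contain it as a parabolic subgroup.

A non-real irreducible group of rank two has nontrivial centre. The group
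$G(2k,2,3)$ contains $k$ scalars. The groups $G_{25}$, $G_{26}$, $G_{27}$,
$G_{29}$, $G_{31}$, $G_{32}$, $G_{34}$ have ranks $3,3,3,4,4,4,6$ and contain
$3,6,6,4,4,6,6$ scalars.
\end{proof}

\begin{lem}\label{norm}
Let $W$ be good, with $V^W=0$.
\begin{enumerate}
\item[\rm(1)] If $W$ is irreducible, then $N(W)/W\C^\times$ is cyclic unless
$W=G(4,2,2)$. In that case it is $S_3$, and its orbits on $\Ell(W)$ have sizes
$1,1,1,3$.
\item[\rm(2)] Every $N(W)$-invariant virtual representation of $W$ is the
restriction of a virtual algebraic representation of $N(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a real group we get a quotient of the group of diagram automorphisms,
and $D_4$ is excluded. For $G(m,1,n)$ with $m\ge3$ and $G(m,2,3)$ with $m\ge4$,
the coordinate hyperplanes form the only orbit of mirrors of size $n$. So
$N(W)$ is monomial, and then $N(W)=G(m,1,n)\C^\times$. For the non-real
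exceptional groups of rank at least three, $N(W)=W\C^\times$
\cite[Proposition 3.13]{BMM}. In rank two, the image of $W$ in
$\mathrm{PGL}_2$ has index at most two in its normalizer unless it is a Klein
four-group. In that case $W$ is $B_2$ or $G(4,2,2)$. For the latter, $\Ell(W)$
consists of the scalars $-1,i,-i$ and one class over each involution of the
four-group.

(2) It suffices to extend each $\lambda\in\Irr W$ to its stabilizer
$N_\lambda$, since induction then extends the orbit sum. If $W$ is irreducible,
first extend $\lambda$ to $W\C^\times$. The obstruction to extending further
lies in $H^2(N_\lambda/W\C^\times,\C^\times)$, which is zero by (1). In general
$N_\lambda$ is conjugate to a product of wreath products
$N_{\lambda_i}\wr S_{k_i}$, and these act on the tensor powers
$\lambda_i^{\otimes k_i}$.
\end{proof}

\section{Standard decompositions}

We write $D(\cX)$ for the bounded derived category of coherent sheaves, with
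its usual enhancement. Let $\cX$ be an orbifold with smooth coarse space $Y$.
\emph{Linear} means compatible with the action of $D(Y)$.

\begin{defn}
A \emph{decomposition} of $D(\cX)$ is a family $(\cD_a)_{a\in\mathbb R}$ of
linear thick subcategories, almost all zero, which generate $D(\cX)$ and
satisfy $\Hom(\cD_a,\cD_b)=0$ for $a<b$. We call $a$ the \emph{index} of the
piece $\cD_a$.
\end{defn}

A decomposition is determined by the subcategories $\cD_{\ge a}$ generated by
the pieces of index at least $a$. Conversely, take a finite increasing chain of
linear admissible subcategories and attach decreasing numbers to its
successive quotients. This defines a decomposition with these quotients as
pieces. In the \emph{external product} of two decompositions, the piece of
index $a$ is the orthogonal sum of the $\cD_b\boxtimes\cD'_c$ with $b+c=a$.
Decompositions can be pulled back along \'etale maps to $Y$, and they satisfy
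\'etale descent \cite{AE}.

For a closed point $y\in Y$, let $D_y$ be the subcategory of complexes
supported over $y$. The projections onto the pieces are linear, so a
decomposition induces one of $D_y$. By Nakayama's lemma, $F\in\cD_a$ if and only
if $F\otimes^L\C_y\in\cD_a$ for all $y$. Thus \emph{a decomposition is
determined by its restrictions to the categories $D_y$}.

For $[V/W]$, the category $D_0$ is the bounded derived category of
$W$-equivariant $\C[[V]]$-modules of finite length. Its simple objects are the
$\lambda\in\Irr W$, placed at the origin.

\begin{lem}\label{rigid}
A $W$-equivariant automorphism of $\C[[V]]$ preserves every piece of every
semiorthogonal decomposition of $D_0$.
\end{lem}

\begin{proof}
The $a$-th piece is generated by one object $F_a$, the projection of the sum of
the simple objects. Represent all the $F_a$ by bounded complexes of
finite-dimensional modules over $\C[V]/\mathfrak m^k$, with $k\ge2$. The group
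$\Gamma$ of equivariant automorphisms of this ring is connected, since it is a
unipotent extension of the centralizer of $W$ in $\GL(V)$. Every element of
$\Gamma$ lifts to $\C[[V]]$.

The conditions $\Ext^*(\phi F_a,F_b)=0=\Ext^*(F_a,\phi F_b)$, for $a<b$, say
that certain finite Koszul complexes are exact. They therefore hold for $\phi$
in an open neighbourhood of $1\in\Gamma$. Any lift of such a $\phi$ maps each
piece into itself, and hence onto itself. This neighbourhood generates $\Gamma$.
\end{proof}

Suppose that we have chosen an $N(W)$-invariant decomposition of $D([V/W])$ for
every irreducible good $W$ of rank at most $r$. For a trivial group we use a
single piece of index $0$, and for a reducible group we use the external
product. These are again invariant under the normalizer.

Say that a good orbifold has \emph{rank at most $r$} if this holds for all the
irreducible factors of its stabilizers. For such an orbifold, a formal
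linearization at $y$ transports our choice to $D_y$. By Lemma \ref{rigid} and
invariance, the result is independent of the linearization. We call it the
\emph{standard} decomposition of $D_y$.

\begin{defn}
A \emph{standard system of rank $r$} is a choice of decomposition of
$D([V/W])$, for every irreducible good $W$ of rank at most $r$, such that
\begin{itemize}
\item[\rm(S1)] each piece is linearly equivalent to $D(Z)$ for some smooth
scheme $Z$ finite over $V/W$;
\item[\rm(S2)] the decomposition is invariant under $N(W)$;
\item[\rm(S3)] it is standard at every point $y\neq0$.
\end{itemize}
\end{defn}

Condition (S3) refers only to groups of smaller rank. Together with Lemma
\ref{rigid} it implies invariance under scalars. So (S2) follows from (S3)
when $N(W)=W\C^\times$.

\section{Main result}

\begin{thm}\label{main}
Let a finite group $G$ act effectively on a smooth connected quasi-projective
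complex variety $X$, and suppose that $X\q G$ is smooth. Let $Z_1,\dots,Z_k$ be
its connected components, in any order. Then there are $X/G$-linear fully
faithful functors $D(Z_i)\to D([X/G])$ giving a semiorthogonal decomposition
\[
D([X/G])=\langle D(Z_1),\dots,D(Z_k)\rangle .
\]
The same holds for every good orbifold.
\end{thm}

There are three steps. Lemma \ref{glue} glues the local models, Lemma
\ref{ident} identifies the resulting pieces, and Proposition \ref{exist}
supplies the local models. In the two lemmas we assume that a standard system
of rank $r$ is given.

\begin{lem}\label{glue}
A good orbifold $\cX$ of rank at most $r$ has a unique decomposition which is
standard at every point. Its pieces are linearly equivalent to twisted derived
categories $D(Z_a,\alpha_a)$, with $Z_a$ smooth and finite over $Y$ and
$\alpha_a\in H^2(Z_a,\Gm)$.

This construction commutes with smooth base change. It also applies to a
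morphism $\cX\to\cY$, with $\cY$ a smooth Deligne--Mumford stack, which
\'etale locally on $\cY$ is the coarse space map of such an orbifold.
\end{lem}

\begin{proof}
On an \'etale chart, pull back the decomposition of the local model. By (S3),
which passes to external products, it is standard at every point. These
decompositions therefore agree on overlaps, and they descend.

Each piece is locally of the form $D(Z)$. A linear autoequivalence of $D(Z)$,
for $Z$ affine, sends $\cO_Z$ to a generator with no self-extensions in nonzero
degrees and with commutative endomorphism ring. This is locally a shifted line
bundle. So the autoequivalence is composed of an automorphism of $Z$ over $Y$,
a line bundle and a locally constant shift. Hence the local schemes $Z$ glue
to some $Z_a$, and the remaining gluing data define a class in
$H^1(Z_a,\Z)\times H^2(Z_a,\Gm)$, as in \cite{To}. The first \'etale cohomology
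group vanishes because $Z_a$ is normal.

The argument is \'etale local on the base, and a smooth base change only adds a
trivial factor to the local models. This gives the last assertions.
\end{proof}

Write $Z_\cX=\bigsqcup_a Z_a$, and $Z_W$ when $\cX=[V/W]$. If $V^W=0$, let
$\Cusp(W)$ be the $N(W)$-set of zero-dimensional components of $Z_W$.

\begin{lem}\label{ident}
\begin{enumerate}
\item[\rm(1)] Let $W$ be irreducible and good, of rank at most $r$. The
components of $Z_W$ of positive dimension are those of $V\q W$. The others lie
over $0$, and $\Cusp(W)\simeq\Ell(W)$ as $N(W)$-sets.
\item[\rm(2)] Fix such bijections. For a good orbifold $\cX$ of rank at most
$r$, the $Y$-scheme $Z_\cX$ is naturally isomorphic to the extended quotient,
and all the classes $\alpha_a$ vanish.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $r$, the case $r=0$ being clear.

(1) Apply (2) in rank $r-1$ to $[(V\smallsetminus0)/W]$. This identifies $Z_W$
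with $V\q W$ away from the origin, compatibly with $N=N(W)$. Both are normal
and finite over $V/W$. So their components of positive dimension agree, and
the other components lie over $0$.

In particular every component of $Z_W$ is an affine space. Its structure sheaf
gives an object of $D([V/W])$, unique once we put its top cohomology in degree
zero. These objects are permuted by $N$, and their classes form a basis of
$K_0([V/W])=\Z[\Irr W]$. By Brauer's permutation lemma, $N$ has the same
permutation character on the components of $Z_W$ as on the conjugacy classes
of $W$. Removing the components of positive dimension, we see that $\Cusp(W)$
and $\Ell(W)$ have the same permutation character for $N/W\C^\times$.

A finite set with an action of a cyclic group is determined by its character.
So is an $S_3$-set whose character does not contain the sign, because its
orbits have size $1$ or $3$. Now apply Lemma \ref{norm}(1).

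(2) By taking products, we have $\Cusp(W)\simeq\Ell(W)$ as $N(W)$-sets for
reducible $W$ too. Stratify $Y$ by the type of the stabilizer. Let $T$ be a
connected stratum, with stabilizer $W$ acting on the normal space $V$. After
removing $\overline T\smallsetminus T$ from $Y$, we may assume that $T$ is
closed. Let $\mathcal T\subset\cX$ be its reduced preimage. The frames of the
normal bundle which identify the stabilizer with $W$ form an $N(W)$-torsor on
$\mathcal T$. It associates a finite \'etale cover of $T$ to each finite
$N(W)/W$-set.

Locally $\cX=T\times[V/W]$ and $Z_\cX=T\times Z_W$. The components of $Z_\cX$
with image $T$ are locally $T\times\Cusp(W)$. Apply Lemma \ref{rigid} to the
decomposition refined into components. It shows that a change of chart permutes
them as its linear part does. They therefore form the cover associated to
$\Cusp(W)$. In the same way, the components of the extended quotient with image
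$T$ form the cover associated to $\Ell(W)$. By (1), the image of every
component is the closure of a stratum. We have thus matched dense open subsets
of two normal schemes finite over $Y$, and this isomorphism extends uniquely.

It remains to remove the twist. We combine Clifford theory with a multiplicity
equal to one, a device used in \cite[\S4]{ABP} to compare cocycles. Let
$E_c\in D_0$ be the exceptional object attached to $c\in\Cusp(W)$, normalized
as above. The class $\xi=\sum_c[E_c]$ in $K_0(D_0)=\Z[\Irr W]$ is
$N(W)$-invariant. By Lemma \ref{norm}(2) it extends to $N(W)$, and so it
defines a virtual vector bundle on $\mathcal T$.

Push this bundle forward to $\cX$ and project it to $D(T',\alpha_a)$, where
$T'$ is a component of $Z_a$ with image $T$. In a chart, the rank of the result
at $c$ is the multiplicity of $[E_c]$ in the projection of $\xi$, which is
$1$. So there is an $\alpha_a$-twisted perfect complex of rank one on $T'$. Its
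determinant is an $\alpha_a$-twisted line bundle, whence $\alpha_a|_{T'}=0$.
Finally, for a smooth Deligne--Mumford stack, restriction to a dense open
substack is injective on $H^2(-,\Gm)$ \cite[Proposition 2.5]{AM}.
\end{proof}

\begin{prop}\label{exist}
A standard system of rank $r$ exists for every $r$.
\end{prop}

This is proved in \S5 and \S6. We fix $r$, argue by induction on the rank
$n\le r$ of $W$, and treat the four kinds of group in turn. Lemmas \ref{glue}
and \ref{ident} are then available in rank $n-1$.

\begin{proof}[Proof of Theorem \ref{main}]
Take $r=\dim X$. The two lemmas give a decomposition into the $D(Z_i)$ in some
order. Each $Z_i$ is smooth and finite over $X/G$, so by Grothendieck duality a
linear embedding of $D(Z_i)$ has both adjoints. Mutations now produce any other
order.
\end{proof}

Pieces with disjoint supports are completely orthogonal. Hence Conjecture A of
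\cite{PV} holds as originally stated whenever, for each $g$, distinct
components of $X^g/C(g)$ have disjoint images in $X/G$.

\section{Real reflection groups}

Let $W$ be a finite reflection group of a Euclidean space $\fa$, which we
identify with its dual. Let $\Phi$ be the set of roots, \emph{all of length
one}. Put
\[
V=\fa\otimes\C,\quad S=\C[V],\quad K=\C(V),\quad R=S^W,\quad A=S\rtimes W .
\]
Then $D([V/W])$ is the bounded derived category of finitely generated
$A$-modules. We write $\partial_\alpha=\alpha^{-1}(1-s_\alpha)\in K\rtimes W$.

The \emph{walls} are the mirrors $\alpha=0$ and the hyperplanes $\alpha=1$, for
$\alpha\in\Phi$. They cut $\fa$ into finitely many open \emph{regions}. For
$\nu$ in a region, define the graded $A$-module
\[
M_\nu=\{f\colon W\nu\to S\ :\ f(x)\equiv f(s_\alpha x)\bmod\alpha
\ \text{ whenever }|\alpha(x)|<1\},
\]
with $(wf)(x)=w(f(w^{-1}x))$. If $|\alpha(\nu)|>1$ for all $\alpha$, then
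$M_\nu\simeq A$.

These congruences are modelled on the equivariant cohomology of Hessenberg
varieties \cite{Ty}. The operators below are those of the Steinberg algebras in
\cite{We}, and the filtration by distance from the origin imitates the
instability stratification of \cite{Ki}.

Every $A$-linear map $M_\nu\to M_{\nu'}$ is given by a unique
$\phi=\sum c_ww\in K\rtimes W$, through the formula
\[
(\phi f)(u\nu')=\sum_w u(c_w)f(uw\nu)\qquad(u\in W).
\]
Composition is multiplication in $K\rtimes W$. The elements of $S$ are
endomorphisms, and $w\colon M_\nu\to M_{w\nu}$ is an isomorphism. The element
$1$ identifies the modules attached to the points of one region $C$, and we
call this module $M_C$.

For $x,y$ in adjacent regions, define the \emph{crossing operator}
$M_x\to M_y$ to be
\[
\alpha\ \text{ if }\alpha(x)>1>\alpha(y),\qquad
1\ \text{ if }\alpha(x)<1<\alpha(y),\qquad
\partial_\alpha\ \text{ if }\alpha(x)<0<\alpha(y).
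\]
The first two clearly respect the congruences. In the third case both $1$ and
$s_\alpha$ map $M_x$ to $M_y$, and the value of $(1-s_\alpha)f$ at $uy$ is
divisible by $u\alpha$. Division preserves the congruences modulo $u\beta$ for
$\beta\ne\pm\alpha$, and gives equal values at $uy$ and $us_\alpha y$.

Given $\nu,\nu'$ and $w$, choose a minimal gallery of regions from $w\nu$ to
$\nu'$. Let $\tau_w\colon M_\nu\to M_{\nu'}$ be $w$ followed by the crossing
operators along this gallery.

\begin{lem}\label{basis}
The $\tau_w$ form a basis of $\Hom_A(M_\nu,M_{\nu'})$, both as a left and as a
right $S$-module. Each $M_\nu$ is a projective $A$-module.
\end{lem}

\begin{proof}
Let $\ell(w)$ be the number of mirrors separating $w\nu$ from $\nu'$. Folding
the gallery shows that $\tau_w$ is $d_ww$ plus terms of smaller $\ell$, where
\[
d_w=\prod_{\alpha(w\nu)>1>\alpha(\nu')}\alpha\ \Big/
\prod_{\alpha(w\nu)<0<\alpha(\nu')}\alpha .
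\]
Let $\phi=\sum c_uu$ be a homomorphism, and let $\ell(w)$ be maximal subject to
$c_w\neq0$. By induction it suffices to show that $c_w\in Sd_w$. We check this
at each prime of height one. Away from the roots the congruences disappear, so
$c_w$ is regular there.

Localize at a root $\alpha$ with $\alpha(\nu')>0$, and put $x=w\nu$. We apply
$\phi$ to functions supported on $\{x,s_\alpha x\}$, written as pairs. If
$\alpha(x)>0$, then $\ell(s_\alpha w)>\ell(w)$, so $c_{s_\alpha w}=0$.
\begin{itemize}
\item If $\alpha(x)>1$, the function $(1,0)$ is sent to $(c_w,0)$ on
$\{\nu',s_\alpha\nu'\}$. So $c_w$ is regular, and it is divisible by $\alpha$
if $\alpha(\nu')<1$.
\item If $0<\alpha(x)<1$, the function $(1,1)$ shows that $c_w$ is regular.
\item If $-1<\alpha(x)<0$, the function $(\alpha,0)$ shows that $\alpha c_w$ is
regular.
\item If $\alpha(x)<-1$, the function $(1,0)$ shows that $c_w$ is regular.
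\end{itemize}
In each case $c_w/d_w$ is regular at $\alpha$, as required. Taking
$M_\nu\simeq A$, we see that $M_{\nu'}$ is free over $S$, and hence projective
over $A$.
\end{proof}

For $\lambda\in\Irr W$ put
\[
E(\lambda)=\inf\{|\nu|^2:\ S\otimes\lambda\text{ is a direct summand of }M_\nu\}.
\]
From now on $W$ is of kind (I) and has rank $n$.

Let $p\in\fa$. A region is \emph{at $p$} if its closure contains $p$. Such a
region is \emph{low} if it contains a point of length less than $|p|$. Put
$Q_p=\bigoplus M_C$, summed over the regions at $p$. Let
$\Lambda_p\subset\End_A(Q_p)$ be the algebra of matrices with entries in
$K\rtimes W_p$. By the proof of Lemma \ref{basis}, each space of entries has
the $S$-basis $(\tau_w)_{w\in W_p}$. So $\Lambda_p$ is generated by $S$, by
$W_p$, and by the crossing operators for the walls through $p$.

Let $B_p$ be the quotient of $\Lambda_p$ by the ideal generated by the
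idempotents $e_C$ of the low regions. It is a graded algebra, finite over $R$.
It is zero unless $p$ is the point nearest to $0$ in the closure of some
region. Modules over $\Lambda_p$ and $B_p$ will be right modules, and we put
$\Delta_pN=N\otimes_{\Lambda_p}Q_p$.

\begin{lem}\label{delta}
The functor $\Delta_p$ is exact. Let $N$ be a $B_p$-module and $N'$ a
$B_{p'}$-module, with $|p'|\le|p|$. Then $\Hom_A(M_\nu,\Delta_pN)=0$ for
$|\nu|<|p|$, and
\[
\Ext_A^*(\Delta_{p'}N',\Delta_pN)=
\begin{cases}\Ext^*_{\Lambda_p}(N',N)&\text{if }p'=p,\\
0&\text{if }p'\notin Wp.\end{cases}
\]
\end{lem}

\begin{proof}
For $x\in W\nu$, let $C_x$ be the region at $p$ which the segment from $p$ to
$x$ enters first. A minimal gallery from $x$ to $C_x$ crosses no wall through
$p$. So it stays minimal when followed by a minimal gallery between two regions
at $p$. Using these galleries in Lemma \ref{basis}, we find that
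$\Hom_A(M_\nu,Q_p)\simeq\bigoplus_x\Lambda_pe_{C_x}$, where $x$ runs over
representatives of the $W_p$-orbits in $W\nu$. Hence
\begin{equation}\label{mackey}
\Hom_A(M_\nu,\Delta_pN)\simeq\bigoplus_x Ne_{C_x}
\end{equation}
for every $\Lambda_p$-module $N$. Taking $M_\nu\simeq A$ shows that $\Delta_p$
is exact. Its right adjoint $\Hom_A(Q_p,-)$ is exact too.

If $\langle x,p\rangle<|p|^2$, then $C_x$ is low. This holds for all $x$ when
$|\nu|<|p|$. When $\nu$ is close to $p'$, it holds for $x=w\nu$ unless $wp'=p$.
So, for a $B_p$-module $N$, (\ref{mackey}) shows that
$\Hom_A(Q_{p'},\Delta_pN)$ is zero if $p'\notin Wp$, and is $N$ if $p'=p$. The
lemma follows by adjunction.
\end{proof}

Fix simple roots $\Pi$, with dominant chamber $\fa_+$. Let
$\HH\subset K\rtimes W$ be generated by $S$ and the elements
$t_\alpha=s_\alpha+\partial_\alpha$ for $\alpha\in\Pi$. This is the graded
Hecke algebra with all parameters equal to $1$, in its polynomial
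representation.

We consider only modules with real weights. A finite-dimensional module is
\emph{tempered} if its weights lie in the closed cone spanned by $\Pi$. It is a
\emph{discrete series} if it is simple and its weights lie in the open cone.
This differs from the usual convention by the Iwahori--Matsumoto involution.

\begin{lem}\label{temp}
The completion of $\HH$ at the central character $Wp$ is Morita equivalent to
the completion of $\Lambda_p^{\rm op}$ at the graded maximal ideal of $R$. The
tempered modules correspond to the modules of finite length over the completion
$\widehat B_p$.
\end{lem}

\begin{proof}
We have $t_\alpha-1=(1-\alpha)\partial_\alpha$. So the completion of $\HH$,
which acts faithfully on $\bigoplus_{x\in Wp}\widehat S_x$, is generated by
this ring and the following operators, for $\alpha\in\Pi$:
\[
\partial_\alpha\colon\widehat S_x\to\widehat S_x\ \text{ if }\alpha(x)=0,\qquad
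(\alpha-1)s_\alpha\colon\widehat S_x\to\widehat S_{s_\alpha x}
\ \text{ if }\alpha(x)\ne0 .
\]
Attach the summand $\widehat S_{w^{-1}p}$ to the Weyl chamber $w\fa_+$.
Identify it with $\widehat S_p$ by $w$, and then with $\widehat S_0$ by
translation. We obtain a category of operators on $\widehat S_0$ whose objects
are the Weyl chambers. It is generated by $\widehat S_0$, by $W_p$, and by one
operator for each crossing of a mirror $\beta=0$ towards the side $\beta>0$.
This operator is $\partial_\beta$ if $\beta(p)=0$, is $\beta$ if $\beta(p)=1$,
and is a unit otherwise.

The anti-automorphism of $K\rtimes W$ which fixes $K$ and sends $w$ to
$\det(w)w^{-1}$ fixes each $\partial_\beta$. It identifies the completion of
$\Lambda_p^{\rm op}$ with the category generated by the same operators, whose
objects are the regions at $p$. Send $w\fa_+$ to the region containing
$p+\varepsilon wy$, for $y\in\fa_+$ and small $\varepsilon>0$. This functor is
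faithful, and it is surjective on objects and on generators. Chambers with the
same image are joined by invertible crossings. So it is an equivalence.

Finally, a region at $p$ is low exactly when it is the image of a chamber
$w\fa_+$ on which $\langle p,-\rangle$ takes a negative value. This says that
the weight $w^{-1}p$ lies outside the cone spanned by $\Pi$.
\end{proof}

We need two facts about $\HH$. The first is a theorem of Chan
\cite[Theorem 1.2]{Chan}, proved for all root systems, crystallographic or not:
\emph{all higher Ext groups from a simple tempered module to a discrete series
vanish}. The anti-automorphism $\bullet$ fixing $S$ and the $t_\alpha$ gives a
duality which preserves weights. So the same vanishing holds in the other
direction.

The second concerns the anti-automorphism $*$ given by $t_\alpha^*=t_\alpha$
and $v^*=-t_{w_0}w_0(v)t_{w_0}$ for linear $v$. The associated duality applies
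$-w_0$ to weights, so it preserves tempered modules and discrete series.
Moreover \emph{it commutes with parabolic induction} \cite[Corollary 1.4]{BM};
the computation there uses no integrality of the roots.

\begin{lem}\label{level}
Let $B=B_p$.
\begin{enumerate}
\item[\rm(1)] Ext groups between $B$-modules are the same over $B$ and over
$\Lambda_p$. The algebra $B$ has finite global dimension.
\item[\rm(2)] $B=\prod_kB^k$, where $B^k$ is a Cohen--Macaulay $R$-module of
dimension $k$ and has global dimension at most $k$. The simple $B^0$-modules
are the discrete series with central character $Wp$.
\end{enumerate}
\end{lem}

\begin{proof}
For $J\subset\Pi$, the parabolic subalgebra of $\HH$ is $\HH_J\otimes\cO_J$.
Here $\HH_J$ is the graded Hecke algebra on the span of $J$, and $\cO_J$ is the
ring of polynomials on $J^\perp$. For a discrete series $\delta$ of $\HH_J$
with weights in $Wp$, put
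\[
I(J,\delta)=\Ind(\delta\otimes\widehat\cO_J),
\]
the completion being taken at $0$. Its quotients of finite length are tempered,
because minimal coset representatives send $J$ to positive roots. So it is a
$\widehat B$-module.

Let $N$ be tempered, and let $N_J$ be the sum of its generalized weight spaces
for weights in the span of $J$. This is a tempered $\HH_J$-module. By Frobenius
reciprocity and Chan's theorem,
\[
\Ext^i_{\widehat\HH}(I(J,\delta),N)=\Ext^i_{\HH_J}(\delta,N_J)=0\qquad(i>0).
\]
In particular $I(J,\delta)$ is a projective $\widehat B$-module. If $N$ is
simple, choose $J$ minimal with $N_J\ne0$. A simple submodule $\delta$ of $N_J$
is then a discrete series, and $N$ is a quotient of $\Ind(\delta\otimes\C_0)$.
Thus every indecomposable projective $\widehat B$-module is a summand of some
$I(J,\delta)$.

(1) It follows that $\Ext^{>0}_{\Lambda_p}(B,N)=0$ for every graded simple
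$B$-module $N$. So the minimal graded projective resolution of
$B\otimes^L_{\Lambda_p}B$ over $B$ is concentrated in degree zero, and
$B\otimes^L_{\Lambda_p}B=B$. This is the first assertion. By Lemma \ref{delta},
the Ext groups over $B$ then vanish above degree $n$.

(2) The module $I(J,\delta)$ is free of finite rank over $\widehat\cO_J$, which
is finite over the centre. So $eB$ is Cohen--Macaulay over $R$ for each
primitive homogeneous idempotent $e$. Using $\bullet$, so is $Be$. A nonzero
$eBf$ is an $R$-module summand of both $eB$ and $Bf$, so these three modules
have the same dimension. Sorting the idempotents by this dimension gives the
product decomposition. The module $I(J,\delta)$ belongs to $B^k$ with
$k=n-|J|$, which gives the statement about $B^0$.

Let $N$ be a graded simple $B^k$-module. Applying the above to $N^*$ and
dualizing, we embed $N$ in some $N_1=\Ind(\delta\otimes\C_0)$, necessarily with
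$n-|J|=k$. The Koszul complex on $I(J,\delta)$ shows that $N_1$ has projective
dimension at most $k$. If $g<\infty$ is the global dimension of $B^k$, then
$\Ext^g(N_1,-)\to\Ext^g(N,-)$ is onto. Hence $g\le k$.
\end{proof}

Let $\cD_a$ be generated by the images of the categories $D^b(B_p)$ under
$\Delta_p$, where $p$ runs over representatives of the $W$-orbits with
$|p|^2=a$.

\begin{lem}\label{energy}
$(\cD_a)$ is a decomposition of $D([V/W])$, with
$\cD_a\simeq\prod_pD^b(B_p)$. A complex lies in $\cD_{\ge a}$ if and only if
its cohomology contains no $\lambda\in\Irr W$ with $E(\lambda)<a$. Conditions
{\rm(S2)} and {\rm(S3)} hold.
\end{lem}

\begin{proof}
By Lemmas \ref{delta} and \ref{level}, the functors $\Delta_p$ are fully
faithful on $D^b(B_p)$, and their images have the required orthogonality. They
have right adjoints $\mathrm{RHom}_A(\Delta_pB_p,-)$. To prove generation, it
suffices to show that no $F\ne0$ is killed by all these adjoints.

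Among the regions $C$ with $\Ext^*(M_C,F)\ne0$, choose one nearest to $0$. Let
$p$ be the nearest point of its closure. The cohomology of $\Hom_A(Q_p,F)$ is
nonzero and consists of $B_p$-modules. Its lowest nonzero cohomology module
receives a nonzero map from $B_p$. So $\Ext^*_A(\Delta_pB_p,F)\neq0$.

By Lemma \ref{delta}, $\cD_{\ge a}$ is right orthogonal to the $M_\nu$ with
$|\nu|^2<a$. Conversely, by adjunction, a complex right orthogonal to these
modules is right orthogonal to all the pieces of index less than $a$. This
gives the description of $\cD_{\ge a}$.

The group $N(W)$ is generated by scalars and by orthogonal maps. The latter
preserve $\Phi$, because all roots have the same length. This gives (S2).

Near $v\in V$, the congruences modulo roots with $\alpha(v)\ne0$ disappear. So
$M_\nu$ becomes the sum of the modules $M_x$ formed for $W_v$, with
$x\in W_v\backslash W\nu$. Hence, at the image of $v$, the category
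$\cD_{\ge a}$ is generated by the $\mu\in\Irr W_v$ with $E(\mu)\ge a$. For a
product of groups the modules $M_\nu$ are external tensor products, so $E$ is
additive. This is (S3).
\end{proof}

\begin{lem}\label{realS1}
If $W\neq H_4$, this decomposition satisfies {\rm(S1)}. For $H_4$ it does so
after a refinement, possibly trivial, which changes nothing away from the
origin.
\end{lem}

\begin{proof}
Apply Lemmas \ref{glue} and \ref{ident} to $[(V\smallsetminus0)/W]$. Away from
the origin, $B^k$ is linearly derived equivalent to $\cO_Z$, for a union $Z$ of
$k$-dimensional components of $V\q W$. So it is there the endomorphism algebra
of a vector bundle on $Z$. Each component of positive dimension occurs exactly
once in this way.

Suppose that $k\ge2$. Having depth at least two, $B^k$ is recovered from its
restriction, so it is an $\cO(Z)$-algebra. It is Cohen--Macaulay and $Z$ is
smooth, so it is locally free. It is Azumaya in codimension one, and hence
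everywhere. Being generically split, it is Morita equivalent to $\cO(Z)$.

The algebra $B^0$ is semisimple. The algebra $B^1$ is a product of graded
hereditary orders, one over each line in $Z$. Consider one of them, with $s$
graded simple modules. By the structure theory of hereditary orders, an
indecomposable graded projective generates a copy of $D(\A^1)$. Its right
orthogonal is generated by an exceptional sequence of $s-1$ simple modules. For
$H_4$ we give these simple modules new indices just above $a$. This does no
harm, because $N(H_4)=H_4\C^\times$ and $H_4$ is not a proper parabolic
subgroup of a group of kind (I).

For the other groups we show that $s=1$ always. The total number of graded
simple modules is the rank of $K_0(D_0)$, which is the number of conjugacy
classes. Therefore
\[
\#\{\text{discrete series}\}+\sum(s-1)=|\Ell(W)|,
\]
and it suffices to find $|\Ell(W)|$ discrete series.

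For $B_n$ and $F_4$, rescale the roots to be crystallographic. The two
parameters then have ratio $\sqrt2$. They are generic in the sense of
\cite{OS}, since the non-generic ratios are rational. By \cite[\S7]{OS}, the
number of discrete series is the number of partitions of $n$ for $B_n$, and is
$9$ for $F_4$. In both cases this is $|\Ell(W)|$.

For the remaining groups, suppose that $p$ lies on no mirror and on exactly $n$
walls $\beta_i=1$. Suppose also that the $\beta_i$ form a basis in which no
coordinate of $p$ vanishes. Then exactly one region at $p$ is not low, and
$B_p=S/(\beta_1,\dots,\beta_n)=\C$. There are enough orbits of such points
(compare \cite{HO}):
\begin{itemize}
\item For $A_n$, the point where every simple root equals $1$.
\item For $I_2(m)$, the points $\alpha=\beta=1$, where the angle between
$\alpha$ and $\beta$ is $j\pi/m$ with $0<j<m$ and $m-j$ odd. This gives
$\lfloor m/2\rfloor$ orbits, with $|p|^2=\cos^{-2}(j\pi/2m)$.
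\item For $H_3$, let $t=(\sqrt5-1)/2$, and let the first two simple roots span
$I_2(5)$. Take the four points at which the simple roots have the values
$(1,1,1)$, $(t^2,t^2,1)$, $(t^2,t^2,t)$ and $(t^2,t^3,t^4)$. Each lies on
exactly three walls, and these are independent. If a coordinate vanished, $p$
would be proportional to a sum of two roots, and in $H_3$ every such sum lies
on a mirror.\qedhere
\end{itemize}
\end{proof}

This proves Proposition \ref{exist} for kind (I). We record the cases needed
below. The constants split off from each $M_\nu$, and $B_0$ is Morita
equivalent to $\End_R(S)$. So $E(\lambda)=0$ exactly for the trivial $\lambda$.
For $A_1\times A_1$, $A_2$ and $B_2$, all other values of $E$ equal $1$, except
\begin{equation}\label{values}
\begin{array}{ll}
A_1\times A_1:&E(\mathrm{sgn})=2,\\
A_2:&E(\mathrm{sgn})=4,\\
B_2:&E(\mathrm{sgn})=4+2\sqrt2,\qquad E(V)=4-2\sqrt2 .
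\end{array}
\end{equation}
Indeed, by the count above each of these indices carries exactly one $\lambda$.
This $\lambda$ is fixed by the diagram automorphism. For the largest index it
is an exceptional object, and $V$ is not exceptional.

\section{The remaining groups}

\subsection*{Kind (II)}

We use the construction of \cite[\S4.3]{PV}, with suitable indices. Fix $L$
larger than every index occurring for the groups $S_k$, $k\le r$. The category
$D([\A^1/\mu_m])$ is generated by the pullback of $D(\A^1/\mu_m)$ and the $m-1$
nontrivial characters at the origin. The latter form an exceptional sequence.
Give these pieces the indices $0,L,\dots,(m-1)L$, in the order required by
semiorthogonality.

The $n$-th external power of this decomposition is $S_n$-invariant, so it
descends to $[V/G(m,1,n)]$. The piece of index $jL$ is the orthogonal sum of
the categories
\[
D([\A^{n_0}/S_{n_0}])\boxtimes
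D([\mathrm{pt}/(S_{n_1}\times\dots\times S_{n_{m-1}})]),
\qquad \sum n_i=n,\quad\sum in_i=j .
\]
Refine the first factor by the decomposition of \S5, and add its indices to
$jL$. By the choice of $L$ this is a decomposition, and it satisfies (S1).

Near a point with exactly $k$ zero coordinates, the stack is
$[\A^k/G(m,1,k)]\times[\A^{n-k}/S_{n-k}]$. The nontrivial characters contribute
only to the first factor. So our decomposition is there the external product of
the one just defined for $G(m,1,k)$ with the standard one for $S_{n-k}$. This
gives (S3). Since $N(W)=W\C^\times$, we also have (S2).

\subsection*{Kind (IV)}

We use the following special case of the window theorem for variation of GIT
quotients \cite[Theorem 2.10]{HL}, \cite[Theorem 3.5.2]{BFK}. A closely related
comparison for cyclic quotients appears in \cite{KPS}.

\begin{thm}\label{window}
Let $\Gamma$ contain a central $\Gm$ of finite index, and let it act linearly
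on $U=U_+\oplus U_-$, with positive weights on $U_+$ and negative weights on
$U_-$. Let $\eta_+\ge\eta_-\ge1$ be the absolute values of the sums of these
weights. Let $\cG_k\subset D([U/\Gamma])$ be generated by the $\cO\otimes\rho$
with $\rho$ of weight in $[0,k)$. Then restriction gives equivalences
\[
\cG_{\eta_+}\simeq D([(U_+\smallsetminus0)\times U_-/\Gamma]),\qquad
\cG_{\eta_-}\simeq D([U_+\times(U_-\smallsetminus0)/\Gamma]).
\]
For $\eta_-\le k<\eta_+$, the subcategory $\cG_k\subset\cG_{k+1}$ is
admissible. The quotient is generated by finitely many completely orthogonal
exceptional objects supported on $U_+\times0$.
\end{thm}

Suppose that $W$ contains exactly $d\ge n$ scalars, and put $Y=V/W$. Let
$\Gamma=W\C^\times$. Identify $\Gamma/W$ with $\Gm$ by $z\mapsto z^d$, and let
this $\Gm$ act on $\A^1$ with weight $-1$. Put
\[
\cX'=[(V\smallsetminus0)\times\A^1/\Gamma],\qquad
\cY'=[(Y\smallsetminus0)\times\A^1/\Gm].
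\]
The ring of $\Gamma$-invariant functions on $V\times\A^1$ is $\cO(Y)$. Over
$Y\smallsetminus0$ the stack $\cX'$ coincides with $[V/W]$. Apply Theorem
\ref{window} with $U_+=\A^1$ and $U_-=V$, after inverting the central $\Gm$. It
gives a linear chain
\[
D(\cX')\simeq\cG_n\subset\dots\subset\cG_d\simeq D([V/W]).
\]

The morphism $\cX'\to\cY'$ satisfies the hypothesis of Lemma \ref{glue} in rank
$n-1$. Pull it back to $(Y\smallsetminus0)\times\A^1$ and apply Lemma
\ref{ident}(2). A $\Gm$-action lifts in at most one way to a finite reduced
cover. So the pieces of $D(\cX')$ live on the stacks
\[
Z'=[(Z\smallsetminus0)\times\A^1/\Gm],
\]
where $Z$ runs over the components of $V\q W$ of positive dimension. They are
untwisted. Indeed, $Z'$ has a dense open substack $[\A^k/\mu_j]$, and
$H^2([\A^k/\mu_j],\Gm)=H^2(\mu_j,\C^\times)=0$.

Since $W$ is good, $Z$ is an affine space with positive weights. Theorem
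\ref{window}, now with $U_+=Z$ and $U_-=\A^1$, gives a chain from $D(Z)$ to
$D(Z')$. Each of its quotients is generated by an exceptional object over the
origin. Let $D(Z)$ keep the index $a$ of $D(Z')$, and give the $j$-th quotient
the index $a-j\varepsilon$, for a small $\varepsilon>0$. Give the quotients of
the first chain decreasing indices below all of these.

The result satisfies (S1). All the new quotients vanish over
$Y\smallsetminus0$, so it satisfies (S3). Both chains are defined by weights
for the scalars, which commute with $N(W)$, so it satisfies (S2).

\subsection*{Kind (III)}

Here we pass to a crepant resolution, as Ishii and Nimura \cite{IN} do for real
groups of rank three. Let $W$ be generated by reflections of order two, with
$n\le3$, and put $H=W\cap\mathrm{SL}(V)$. Then $V/H$ is the double cover of
$Y=V/W$ branched along the discriminant $\delta=0$. Let $\iota$ be its
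involution.

By \cite{KV,BKR}, $M=H\text{-Hilb}(V)$ is a crepant resolution of $V/H$, and
the universal family gives an equivalence $D(M)\simeq D([V/H])$. This family is
$W$-equivariant, so it also gives a linear equivalence
\[
\Psi\colon D([M/\iota])\longrightarrow D([V/W]),\qquad\Psi(\cO)=\cO .
\]

\emph{Rank two.} For $A_1\times A_1$, $A_2$, $B_2$ and $G(4,2,2)$, the curve
$\delta=0$ has a node, a cusp, a tacnode and an ordinary triple point,
respectively. The surface $M/\iota$ is given by the canonical resolution
\cite[III.7]{BHPV}. One blows up the origin, and then the one remaining node
for $B_2$, or the three remaining nodes for $G(4,2,2)$. The stack $[M/\iota]$
is the square root stack of $M/\iota$ along the smooth branch divisor $\Sigma$.

Let $\cN_i\subset D([M/\iota])$ be the pullback of the kernel of the
pushforward from the $i$-th blow-up to $Y$. Let $\cN$ be the right orthogonal
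of $D(Y)$. The blow-up and root stack formulas give a chain of admissible
subcategories
\begin{equation}\label{chain}
0=\cN_0\subset\cN_1\subset\dots\subset\cN_l\subset\cN\subset D([M/\iota]).
\end{equation}
Its quotients are the derived categories of the centres, then $D(\Sigma)$, and
then $D(Y)$.

\begin{lem}\label{match}
For $A_1\times A_1$, $A_2$ and $B_2$, the equivalence $\Psi$ carries
{\rm(\ref{chain})} to the chain $(\cD_{\ge a})$ of \S5.
\end{lem}

\begin{proof}
Both $\Psi\cN$ and $\cD_{\ge1}$ consist of the complexes without invariants.
Here $H$ is cyclic of order $m=2,3,4$, and $M$ contains a chain of curves
$C=C_1+\dots+C_{m-1}$. The tautological bundles have degree $\delta_{ij}$ on
$C_j$. So $\Psi$ sends the $\cO_{C_i}(-1)$ to the nontrivial characters of $H$,
and $\cO_C(C)[1]$ to the trivial character, all placed at the origin.

The first exceptional divisor pulls back to $C$, because the quadratic
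invariant vanishes to order one along each $C_i$. Thus $\cN_1$ is generated by
$\cO_C(C)$. Its image is a shift of a character of $W/H$ lying in $\Psi\cN$,
which must be $\mathrm{sgn}$. For $B_2$, the category $\cN_2$ is generated by
$\cN_1$ and $\cO_{C_1}(-1)\oplus\cO_{C_3}(-1)$. The image of the latter is the
reflection representation. Now compare with (\ref{values}).
\end{proof}

For $G(4,2,2)$ we take (\ref{chain}) as the definition. The two blow-ups get
the indices $6$ and $5$. The divisor $\Sigma$ is the disjoint union of three
affine lines and a $\PP^1$. The lines get the index $1$. The two steps of
$\langle\cO(-1)\rangle\subset D(\PP^1)$ get $5/3$ and $4/3$, and $D(Y)$ gets
$0$. Conditions (S1)--(S3) are clear.

\medskip

\emph{Rank three.} Let $W$ be $G_{24}$ or $G(4,2,3)$. Its parabolic subgroups
of rank two are among the four groups above. Along the corresponding curves in
$Y\smallsetminus0$, the rank two construction prescribes a sequence of blow-ups
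of curves, each with an index.

\begin{lem}\label{model}
There is a morphism $\widetilde Y\to Y$ whose exceptional divisors are exactly
the images of the crepant divisors over $V/H$. It consists of blow-ups of
points over the origin, possibly weighted, followed by blow-ups of smooth
curves in the smooth locus. These curves are the closures of the prescribed
ones, taken in order of decreasing index.
\end{lem}

\begin{proof}
The prescribed curves account for the crepant divisors whose centre is not the
origin. The others correspond to the conjugacy classes in $H$ of age one
without eigenvalue $1$ \cite{IR}. A divisor over $Y$ with discrepancy $k$,
along which $\delta$ vanishes to order $2k$, gives a crepant divisor. Also, an
integral curve which is proper and birational over a smooth curve is smooth. So
a centre which is smooth at one stage stays smooth.

For $G_{24}$ we have $H=\mathrm{PSL}_2(\mathbb F_7)$. There is one class as
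above, of elements of order $7$. Let $f_4,f_6,f_{14}$ be Klein's invariants.
The curves $f_4=0$ and $f_6=0$ in $\PP^2$ are smooth, and $\delta$ has degree
$42$ and contains the monomial $f_{14}^3$ \cite{El}. Blow up the origin with
weights $(1,1,2)$. The monomial $f_{14}^3$ has weight $6$, and every other
monomial of degree $42$ has weight at least $7$. The discrepancy is $3$, so
this is the required divisor.

Let $v\neq0$ have stabilizer $A_2$ or $B_2$. The stabilizer of $[v]$ in
$\mathrm{PSL}_2(\mathbb F_7)$ is not cyclic, so $[v]$ lies on neither of the two
smooth curves. The image of $\C v$ in $Y$ is therefore
$u\mapsto(au^2,bu^3,cu^7)$ with $ab\ne0$. Its strict transform lies in the
smooth chart with coordinates $f_4$, $f_6/f_4$, $f_{14}/f_4^2$. It is smooth,
since $f_6/f_4=bu/a$. All the prescribed centres are birational to these two
curves.

For $G(4,2,3)$ there are two classes as above, of types $\frac14(1,1,2)$ and
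$\frac18(1,2,5)$. Coordinates on $Y$ are $a=\sum x_i^4$,
$b=\sum_{i<j}x_i^4x_j^4$ and $c=(x_1x_2x_3)^2$, and
\[
\delta=c\,(a^2b^2-4b^3-4a^3c^2+18abc^2-27c^4).
\]
Blow up the origin, and then the origin of the chart $(a,b/a,c/a)$. With
$b=a^2\beta$ and $c=a^2\gamma$ we get
\[
\delta=a^8\gamma\,(\beta^2-4\beta^3-4a\gamma^2+18a\beta\gamma^2-27a^2\gamma^4).
\]
The two discrepancies are $2$ and $4$, and $\delta$ vanishes to orders $4$ and
$8$. So these are the required divisors.

The curve for $A_1\times A_1$ is $c=0$, $4b=a^2$, which is smooth. The curve
for $A_2$ is $(3u^2,3u^4,u^3)$, which is smooth after the first blow-up. The
curve for $G(4,2,2)$ is $\beta=\gamma=0$, and it is blown up first. The next
centre is the smooth curve $\gamma(\beta^2-4a\gamma^2)=0$ in the exceptional
divisor $\PP^1\times\A^1$.
\end{proof}

Let $M'$ be the normalization of $\widetilde Y$ in $\C(V/H)$. In both groups
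$\iota$ is induced by the scalar $-1$. It thus lies in a connected group of
automorphisms, and it fixes each crepant divisor. So the exceptional divisors
of $M'\to V/H$ are exactly the crepant ones, and $M'$ is terminal. Each of them
is the preimage of a $\mathbb Q$-Cartier divisor on $\widetilde Y$, and $V/H$
is $\mathbb Q$-factorial. So $M'$ is $\mathbb Q$-factorial.

Hence $M'$ is joined to $M$ by flops, and it is smooth \cite{Ko}. These flops
are equivariant for the scalars, so the flopped curves lie over the origin. For
each flop, the structure sheaf of the fibre product induces a derived
equivalence \cite{Br,Ch}. This kernel is $\iota$-equivariant. We obtain a
linear equivalence $D([M'/\iota])\simeq D([V/W])$ which equals $\Psi$ over
$Y\smallsetminus0$.

Regard the weighted blow-up as a smooth stack. Then $[M'/\iota]$ is the square
root stack of $\widetilde Y$ along a smooth divisor $\Sigma$, and we again have
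the chain (\ref{chain}). We refine it and choose indices as follows.
\begin{itemize}
\item A blow-up of a point contributes an exceptional collection; in the
weighted case this is Theorem \ref{window}. These objects get large indices.
\item A blow-up of a curve contributes the derived category of that curve, with
its prescribed index.
\item The components of $\Sigma$ are the strict transforms of the components of
$\delta=0$ and, for $G(4,2,3)$, of the divisor $\PP^1\times\A^1$ above. Each is
a smooth surface, proper and birational over $V^s/C(s)$ for a reflection $s$,
or over $\PP^1\times\A^1$. So it is obtained from that smooth surface by
blowing up points over the origin. Give $D(V^s/C(s))$ the index $1$, and the
two copies of $D(\A^1)$ the indices $5/3$ and $4/3$, as in rank two. The
exceptional objects get indices slightly above these.
\item $D(Y)$ gets the index $0$.
\end{itemize}
The indices decrease along the chain, because the smallest index of a blown-up
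curve is $4-2\sqrt2>1$ for $G_{24}$, and is $2>5/3$ for $G(4,2,3)$. Condition
(S1) holds by construction. Over $Y\smallsetminus0$ the construction is locally
the product of a line with the rank two construction, so (S3) follows from
Lemma \ref{match}. Finally $N(W)=W\C^\times$, which gives (S2).

This completes the proof of Proposition \ref{exist}, and with it the proof of
Theorem \ref{main}.

\section{Examples}

\textsc{Example 1.} \emph{Surfaces.} If $\dim X=2$ and $g\neq1$, then
$X^g/C(g)$ is normal of dimension at most one. So Theorem \ref{main} applies
whenever $X/G$ is smooth.

\bigskip

\textsc{Example 2.} \emph{Monodromy exchanging two mirrors.} Let $G$ be
dihedral of order $16$, and let $W\subset G$ be a subgroup of type $B_2$. Let
$E$ be an elliptic curve, on which $G/W$ acts by a translation of order two,
with quotient $E'$. For $X=\C^2\times E$ we obtain
\[
D([X/G])=\langle D(E'),\,D(E'),\,D(\A^1\times E),\,D(X/G)\rangle,
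\]
with indices $4+2\sqrt2$, $4-2\sqrt2$, $1$, $0$. The monodromy along $E'$ is
the diagram automorphism of $B_2$. The connected surface $\A^1\times E$ has two
branches over each point of $E'$, one for each class of mirrors. They have the
same index because all roots were given the same length.

\bigskip

\textsc{Example 3.} \emph{The group $G_{25}$.} This is of kind (IV), with
$d=n=3$. The extended quotient has ten components of positive dimension. Their
weights for $\C^\times/\mu_3$ are $(2,3,4)$ once, $(1,2)$ twice, $(2)$ twice
and $(1)$ five times. A component whose weights have sum $\eta$ contributes
$\eta-1$ exceptional objects, so there are $8+4+2=14$ of these. The total of
$24$ pieces is the number of conjugacy classes of $G_{25}$.

\end{document}
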